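\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition*}{Definition}
\newtheorem*{iformal}{Theorem \ref{formal}}
\newtheorem*{igaga}{Corollary \ref{gaga}}
\newtheorem*{ifinite}{Theorem \ref{finite}}
\newtheorem*{ikahler}{Theorem \ref{kahler}}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Formal Quotients by Proper Equivalence Relations are Algebraic}
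\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic zero, a finite equivalence relation on an algebraic variety need not have a quotient. We determine when it does. We first prove, in any characteristic, that a proper equivalence relation has a geometric quotient if and only if formal invariant functions separate its classes. In particular, if the quotient of a complex variety, compact or not, by a proper algebraic equivalence relation is a complex space, then it is an algebraic space. For finite relations we show that the only obstructions are certain derivations at the generic points of subschemes, so that existence is decidable in the affine case. Finally, every finite set theoretic equivalence relation that preserves a K\"ahler metric has a quotient, and a local form of this condition is both necessary and sufficient.
\end{abstract}
\maketitle

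\section{Introduction}

When does a finite equivalence relation $R$ on a variety $X$ have a quotient? Koll\'ar proved that it always does in positive characteristic, and showed that in characteristic zero a set theoretic relation can fail to have one even when $X$ is smooth (\cite{Kol}). Raicu studied the related question of whether the ideal of $R$ is generated by differences $f(x)-f(y)$. He proved this for toric relations on affine toric varieties, and obtained quotients for the finite ones as a consequence (\cite{Rai}). We show that a much weaker property characterizes the existence of the quotient, for all finite and even all proper relations: the ideal has to be generated by differences only up to radical, and only formally along each equivalence class.

We work over an algebraically closed field $k$. A \textit{space} is a separated algebraic space of finite type over $k$, and its \textit{points} are its $k$-points. Algebraic spaces cannot be avoided, since the quotient of a smooth variety need not be a scheme.

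\begin{definition*}
An equivalence relation on a space $X$ is a closed subspace $R\subset X\times X$ whose points form an equivalence relation on the points of $X$. It is proper (finite) if both projections $p_1,p_2:R\to X$ are. A function or a morphism $f$ is invariant if $f\circ p_1=f\circ p_2$ on $R$. A geometric quotient $q:X\to X/R$ is a proper surjective invariant morphism of spaces whose fibers are the equivalence classes, and for which $\OO_{X/R}$ is the sheaf of invariant sections of $q_*\OO_X$.
\end{definition*}

Nothing is required of the scheme structure of $R$. The definition therefore covers both the scheme theoretic relations of \cite{Rai} and the set theoretic ones of \cite{Kol}, for which $X$ and $R$ are reduced. For a class $F$, let $A_F$ be the ring of \textit{formal invariants} along $F$. Its elements are the functions on the formal completion of $X$ along $F$ whose two pullbacks to the completion of $R$ along $F\times F$ agree. Let $\n_F\subset A_F$ be the ideal of those that vanish on $F$. Our first result is the following.

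\begin{iformal}
Let $R$ be a proper equivalence relation on a space $X$, with ideal $I$. Then $X/R$ exists if and only if for every class $F$ there are $f_1,\dots,f_r\in A_F$ and an integer $N$ such that
\[I^N\subset\bigl(f_1(x)-f_1(y),\dots,f_r(x)-f_r(y)\bigr)\]
on the completion of $X\times X$ along $F\times F$.
\end{iformal}

This is the algebraic counterpart of a theorem of Cartan (\cite{Car}), by which the quotient of a reduced complex space by a proper equivalence relation is a complex space exactly when invariant holomorphic functions locally separate the classes. Since the $f_i$ may be transcendental, the analytic and the algebraic existence problems turn out to be the same.

\begin{igaga}
Let $R$ be a proper equivalence relation on a space $X$ over $\C$. Then $X/R$ exists if and only if the ringed space $X^{\an}/R^{\an}$ is a complex space, and in that case $(X/R)^{\an}=X^{\an}/R^{\an}$.
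\end{igaga}

For instance, a proper holomorphic map with connected fibers from a quasi-projective variety onto a normal complex space is algebraic if and only if its fibers have bounded degree (Corollary \ref{maps}).

For finite relations we can say exactly what goes wrong. A closed subspace $Z\subset X$ of dimension $d$, not necessarily reduced, \textit{has enough rational invariants} if it carries $d$ invariant rational functions that are algebraically independent on each $d$-dimensional component (see Section \ref{secfinite}).

\begin{ifinite}
In characteristic zero, a finite equivalence relation on $X$ has a geometric quotient if and only if every closed subspace of $X$ has enough rational invariants. This happens if and only if the fibers of $Z\to Z/R$ have bounded length as $Z$ runs over the finite subschemes of $X$.
\end{ifinite}

A lack of rational invariants is always witnessed by a nonzero derivation, as in the examples of Holmann and Koll\'ar (\cite{Hol}, \cite{Kol}). This gives an algorithm that decides whether the quotient of an affine scheme exists (Corollary \ref{algorithm}). It also leads to a criterion of a quite different nature.

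\begin{ikahler}
Let $R$ be a finite set theoretic equivalence relation on a space $X$ over $\C$. If $X$ has a K\"ahler form $\omega$ with $p_1^*\omega=p_2^*\omega$ on the smooth locus of $R$, then $X/R$ exists. More precisely, $X/R$ exists if and only if every class has a saturated neighborhood with an invariant closed $(1,1)$-form that is generically nondegenerate on every subvariety.
\end{ikahler}

Here forms have $C^\infty$ local potentials. No finite order of differentiability would suffice (Example \ref{sharp}).

Quotients were previously known to exist for flat scheme theoretic relations (see \cite{KM}), and for finite set theoretic relations when $X$ is normal and $X,R$ are pure dimensional (\cite{Kol}), or when $R$ respects a suitable stratification (\cite{KolMMP}, Theorem 9.21). Witaszek reduced the finite problem in mixed characteristic to characteristic zero (\cite{Wit}). For compact $X$, the algebraicity of analytic quotients goes back to Artin's work on modifications (\cite{ArtII}). For noncompact $X$, the closest result we know is that of Bakker, Brunebarbe and Tsimerman, who algebraize proper holomorphic maps that are definable in an o-minimal structure (\cite{BBT}). They point out that, for arbitrary targets, definability cannot be replaced by algebraicity of the equivalence relation. Corollary \ref{maps} shows that this failure is confined to a finite bijective map.

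Section \ref{prelim} collects the results we quote and two lemmas on quotients. In Section \ref{secformal} we prove Theorem \ref{formal}, by applying Artin approximation to the graph of $(f_1,\dots,f_r)$, and draw its analytic consequences. Section \ref{secfinite} treats finite relations, and Section \ref{seckahler} proves the K\"ahler criterion.

\section{Preliminaries}\label{prelim}

\subsection{Three standard theorems}
Write $T=(T_1,\dots,T_r)$, $S=\Spec k[[T]]$ and $S_n=\Spec k[T]/(T)^{n+1}$.

\smallskip\noindent\textit{Existence} (\cite{EGA}, 5.1.8; \cite{Knu}, V.6). Let $X$ be a space. Then $\Gamma\mapsto(\Gamma\times_SS_n)_n$ is a bijection from the closed subspaces of $X\times S$ that are proper over $S$ to the compatible systems of closed subspaces of the $X\times S_n$ that are proper over $S_n$.

\smallskip\noindent\textit{Approximation} (\cite{Art}, Theorem 1.12). Let $\mathcal G$ be a functor from $k[T]$-algebras to sets that commutes with filtered colimits. Given $\xi\in\mathcal G(k[[T]])$ and $n\geq0$, there are an affine \'etale neighborhood $(U,u_0)$ of $0\in\A^r$ and an element of $\mathcal G(\OO(U))$ with the same restriction to $S_n$ as $\xi$.

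\smallskip\noindent\textit{Descent} (\cite{Ryd}, Section 5). Proper surjections of spaces are of effective descent for quasi-compact \'etale morphisms of algebraic spaces.

\smallskip
We also use that the \'etale site is insensitive to nilpotents, and that an algebraic space locally of finite type over $k$ is a space if it receives a proper surjection from one.

\subsection{Geometric quotients}
Let $R$ be a proper equivalence relation on $X$. A subset is \textit{saturated} if it is a union of classes. A closed subspace or a saturated open subspace $Z\subset X$ carries the proper relation $R_Z=R\cap(Z\times Z)$, and we write $Z/R$ for $Z/R_Z$. By flat base change, the property of being a geometric quotient is \'etale local on the target.

Part (a) of the next lemma shows that, for finite relations, our geometric quotients are those of \cite{Kol} and \cite{Rai}, taken in the category of spaces. Part (b) is a variant of \cite{Kol}, Lemma 17.

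\begin{lemma}\label{basic}
(a) A geometric quotient $q:X\to Y$ is the coequalizer of $p_1,p_2$ in the category of spaces.

(b) If there is a proper invariant morphism of spaces $g:X\to V$ whose fibers are finite unions of classes, then $X/R$ exists.
\end{lemma}

\begin{proof}
(a) Let $u:X\to V$ be invariant, and let $Y'\subset Y\times V$ be the scheme theoretic image of the proper map $(q,u)$. Then $Y'\to Y$ is proper and bijective, hence finite. The direct image of $\OO_{Y'}$ is an $\OO_Y$-subalgebra of $q_*\OO_X$ consisting of invariants, so $Y'\simeq Y$ and $u$ factors through $q$. The factorization is unique because $\OO_Y\to q_*\OO_X$ is injective and $V$ is separated.

(b) Let $Y$ be the relative spectrum of the coherent algebra of invariant sections of $g_*\OO_X$. The induced map $q:X\to Y$ is proper, surjective and invariant, and $\OO_Y$ is the sheaf of invariants. It remains to see that a fiber $q^{-1}(y)$ is a single class. It is a finite union of classes, so each class $F$ in it is open and closed. Change base to the henselization $\OO^h_{Y,y}$. By Stein factorization, the idempotent functions on $X$, and on $R$, now correspond bijectively to the open and closed subsets of the fiber over $y$. If $e$ corresponds to $F$, then $p_1^*e$ and $p_2^*e$ both correspond to $F\times F$. Hence $e$ lies in the local ring $\OO^h_{Y,y}$, and $e=1$.
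\end{proof}

A \textit{chart} is an \'etale morphism of spaces $e:X'\to X$, together with an equivalence relation $R'$ on $X'$ that maps into $R$, such that $R'\to X'\times_{X,p_i}R$ is an isomorphism for $i=1,2$. Then $R'$ is proper, each class of $R'$ maps bijectively onto a class of $R$, and $e(X')$ is open and saturated. The following gluing argument is modeled on the one used for flat groupoids in \cite{KM} and \cite{RydQ}.

\begin{lemma}\label{chart}
If $(X',R')$ is a chart and $X'/R'$ exists, then $e(X')/R$ exists. In particular, a union of saturated open sets that have quotients has a quotient.
\end{lemma}

\begin{proof}
We may assume that $e$ is surjective. Put $Y'=X'/R'$, $X''=X'\times_XX'$ and $R''=R'\times_RR'$. Either projection makes $(X'',R'')$ a chart over $(X',R')$; fix one of them. The two pullbacks of $X''\to X'$ to $R'$ are both identified with $R''$. Since $R'\to X'\times_{Y'}X'$ is a surjective closed immersion, this identification extends uniquely to $X'\times_{Y'}X'$. The cocycle condition is an equality of morphisms between \'etale spaces. It can be checked on points, where it is the transitivity of $R''$.

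By descent, there is an \'etale $Y''\to Y'$ with $X''=X'\times_{Y'}Y''$ and $R''=R'\times_{Y'}Y''$. Thus $Y''=X''/R''$. The same holds for the other projection, and quotients are unique. We obtain two \'etale maps $Y''\rightrightarrows Y'$, each of which pulls back to the corresponding projection $X''\to X'$.

A class of $R''$ has the form $F_1\times_FF_2$, where $F_1,F_2$ are classes of $R'$ over one class $F$ of $R$. So the unramified map $Y''\to Y'\times Y'$ is injective on points, and is therefore a monomorphism. By \'etale base change, $Y''\times_{Y'}Y''$ is the quotient of $X''\times_{X'}X''$. Lemma \ref{basic}(a) now shows that the identity, inverse and composition of the groupoid $X''\rightrightarrows X'$ descend. Hence $Y''\rightrightarrows Y'$ is an \'etale equivalence relation, and it defines an algebraic space $Y$.

We get a map $q:X\to Y$ with $X'=X\times_YY'$. It is invariant, as one sees on the \'etale cover $R'\to R$, and $R'=R\times_YY'$. Since its base change to $Y'$ is a geometric quotient, so is $q$.

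For the last assertion, pass to a finite subcover and use its disjoint union as a chart.
\end{proof}

\section{Algebraization of formal quotients}\label{secformal}

In this section the characteristic is arbitrary. We prove the formal criterion in the following local form.

\begin{theorem}\label{formal}
Let $R$ be a proper equivalence relation on a space $X$, with ideal $I$. For a class $F$, the following are equivalent:
\begin{enumerate}
\item[(i)] $F$ has a saturated open neighborhood that has a geometric quotient.
\item[(ii)] There are $f_1,\dots,f_r\in A_F$ and $N\geq1$ such that $I^N\subset(f_i(x)-f_i(y))_{i}$ on the completion of $X\times X$ along $F\times F$.
\end{enumerate}
If $R$ is finite, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $\n_F$ generates an ideal of finite colength in $\widehat\OO_{X,F}=\prod_{x\in F}\widehat\OO_{X,x}$.
\end{enumerate}
The quotient $X/R$ exists if and only if these conditions hold for every class.
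\end{theorem}

\subsection{Approximating the graph}

\begin{proof}[Proof of Theorem \ref{formal}]
The last assertion follows from Lemma \ref{chart}. If (i) holds, with quotient map $q$ onto $Y$, let the $f_i$ be the pullbacks of generators of the maximal ideal of $\widehat\OO_{Y,q(F)}$. Their differences define the completion of $X\times_YX$, which has the same support as $R$. This gives (ii).

Assume (ii). A formal invariant takes a single value on $F$, so we may assume $f_i\in\n_F$. Restricting the inclusion in (ii) to $X\times\{x_0\}$, with $x_0\in F$, we find that
\begin{equation}\label{def}
(f_1,\dots,f_r)\text{ is an ideal of definition of the completion of $X$ along $F$.}
\end{equation}
For finite $R$, the existence of $f_i\in\n_F$ satisfying \eqref{def} is condition (iii). It remains to deduce (i) from (ii), and from \eqref{def} alone when $R$ is finite. We may assume $r\geq1$.

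For a $k[T]$-algebra $\Lambda$, let $\mathcal G(\Lambda)$ be the set of finitely presented closed subspaces $\Gamma\subset X_\Lambda$ with the following properties:
\begin{enumerate}
\item[(a)] $\Gamma$ is proper over $\Lambda$.
\item[(b)] The ideal of $\Gamma$ is \'etale locally generated by $r$ elements.
\item[(c)] $p_1^{-1}\Gamma=p_2^{-1}\Gamma$ as closed subspaces of $R_\Lambda$.
\item[(d)] $I^N$ pulls back to the zero ideal on $\Gamma\times_\Lambda\Gamma$.
\end{enumerate}
When $R$ is finite we omit (d). Each property is preserved by base change, and holds at a finite stage of a filtered colimit if it holds at the colimit. So $\mathcal G$ is a functor that commutes with filtered colimits.

Let $X_n\subset X$ be defined by $(f_1,\dots,f_r)^{n+1}$. By \eqref{def} it is a thickening of $F$, and so is proper over $k$. The $f_i$ define maps $X_n\to S_n$, whose graphs $\Gamma_n\subset X\times S_n$ form a compatible system. By the existence theorem, they come from a closed subspace $\Gamma\subset X\times S$ that is proper over $S$.

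We claim that $\Gamma\in\mathcal G(k[[T]])$. The closed points of $\Gamma$ are the $(x,0)$ with $x\in F$. At such a point, the completed ideal of $\Gamma$ in $\widehat\OO_{X,x}[[T]]$ is $(T_1-f_1,\dots,T_r-f_r)$, since this is true modulo every power of $(T)$. Nakayama's lemma gives (b). Properties (c) and (d) assert equalities between closed subspaces of $R\times S$, respectively $X\times X\times S$, that are proper over $S$. They can therefore be checked over each $S_n$. There (c) holds because the $f_i$ are invariant, and (d) holds because the differences $f_i(x)-f_i(y)$ vanish on $X_n\times_{S_n}X_n$.

By approximation, there are an \'etale neighborhood $(U,u_0)$ of $0\in\A^r$ and a closed subspace $X'\subset X\times U$, belonging to $\mathcal G$, whose restriction to $S_1$ is $\Gamma_1$. We show that the projection $e:X'\to X$ is \'etale at $(x,u_0)$ for all $x\in F$. By (b), the completed ideal of $X'$ in $\widehat\OO_{X,x}[[T]]$ has generators $g_1,\dots,g_r$, and
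\[(g_1,\dots,g_r)+(T)^2=(T_1-f_1,\dots,T_r-f_r)+(T)^2.\]
Reduce modulo the maximal ideal of $\widehat\OO_{X,x}$. The images of the $g_i$ then form a basis of $(T)/(T)^2$, so the matrix $(\partial g_i/\partial T_j)$ is invertible, as required. Since $X'\to U$ is proper, we can shrink $U$ so that $e$ is \'etale everywhere. When $R$ is finite, we can also arrange that $X'\to U$ is finite.

By (c), the subspace $R'=p_1^{-1}X'=p_2^{-1}X'$ of $R\times U$ is an equivalence relation on $X'$, and $(X',R')$ is a chart whose image contains $F$. The proper map $X'\to U$ is $R'$-invariant. Its nonempty fibers are single classes by (d), or are finite when $R$ is finite. So $X'/R'$ exists by Lemma \ref{basic}(b), and (i) follows from Lemma \ref{chart}.
\end{proof}

\subsection{Analytic quotients}
Now let $k=\C$. We write $X^{\an}/R^{\an}$ for the topological quotient of $X^{\an}$, equipped with the sheaf of invariant holomorphic functions.

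\begin{corollary}\label{gaga}
Let $R$ be a proper equivalence relation on a space $X$ over $\C$. Then $X/R$ exists if and only if the ringed space $X^{\an}/R^{\an}$ is a complex space, and in that case $(X/R)^{\an}=X^{\an}/R^{\an}$.
\end{corollary}

\begin{proof}
If $q:X\to Y$ is a geometric quotient, then $q^{\an}$ is proper and surjective, so $Y^{\an}$ has the quotient topology. Analytification is exact and commutes with proper direct images. Hence $\OO_{Y^{\an}}$ is the sheaf of invariant holomorphic functions.

Conversely, suppose that $X^{\an}/R^{\an}$ is a complex space, and let $F$ be a class. A local embedding in $\C^r$ near the image of $F$ gives invariant holomorphic functions $f_1,\dots,f_r$ near $F$, whose differences vanish exactly on $R$. By the Nullstellensatz and the compactness of $F\times F$, the ideal of these differences contains a power of $I$ near $F\times F$. The thickenings of $F$ are proper over $\C$, so the $f_i$ are algebraic on each of them and define elements of $A_F$. Now apply Theorem \ref{formal}.
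\end{proof}

Call a holomorphic map with source $X^{\an}$ \textit{algebraic} if it is the analytification of a morphism from $X$ to a space, up to an isomorphism of the target. The degree of a projective algebraic set will mean the sum of the degrees of its components.

\begin{corollary}\label{maps}
Let $X$ be a reduced space over $\C$, and let $g:X^{\an}\to V$ be a proper holomorphic surjection onto a reduced Hausdorff complex space.

(a) If $R=\{(x,y):g(x)=g(y)\}$ is Zariski closed, then $g$ is an algebraic map followed by a finite bijective holomorphic map. If moreover $V$ is weakly normal, or $g_*\OO_{X^{\an}}=\OO_V$, then $g$ is algebraic.

(b) If $X\subset\mathbb P^n$ is quasi-projective and $g$ has connected fibers, then $R$ is Zariski closed if and only if the fibers of $g$ have bounded degree.
\end{corollary}

\begin{proof}
(a) Give $R$ its reduced structure. Its projections are proper, since their analytifications are. Local embeddings of $V$ provide the $f_i$ as in the previous proof, so $Y=X/R$ exists and $Y^{\an}=X^{\an}/R^{\an}$. Thus $g$ factors through a proper bijective map $Y^{\an}\to V$. Under either additional hypothesis, this map is an isomorphism.

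(b) The fibers of the morphism $p_1:R\to X$ have bounded degree if $R$ is algebraic. Conversely, if the degrees are bounded, then the reduced fibers of $g$ form a bounded family. So they all occur in a family $\mathcal Z\subset X\times H$ that is flat and proper, with connected fibers, over a scheme $H$ of finite type. Let $H_0$ be the set of those $h$ for which $g(\mathcal Z_h)$ is a point. In the classical topology, $H_0$ is open by the maximum principle, and closed because $\mathcal Z\to H$ is an open map. Hence $H_0$ is a union of connected components of $H$. The set $R$ is the image of $(\mathcal Z\times_H\mathcal Z)|_{H_0}$, so it is constructible. Being classically closed, it is Zariski closed.
\end{proof}

\begin{example}
Let $g$ be a proper period map of a polarized integral variation of Hodge structure on a smooth variety. The set $R$ is Zariski closed by the theorem of Cattani, Deligne and Kaplan (\cite{CDK}; see the introduction of \cite{BBT}). So the Stein factorization of $g$ and the weak normalization of its image are algebraic. This recovers a part of Griffiths' conjecture without o-minimality. The full conjecture is proved in \cite{BBT}; see \cite{LS} for recent work that also starts from the relation $R$.
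\end{example}

\section{Finite relations in characteristic zero}\label{secfinite}

In this section $k$ has characteristic zero and $R$ is finite. For a space $Z$ of dimension $d$, let $Q(Z)$ be the product of its local rings at the generic points of the $d$-dimensional components. If $Z\subset X$ is closed, the projections induce two maps $Q(Z)\rightrightarrows Q(R_Z)$. We say that $Z$ \textit{has enough rational invariants} if their equalizer contains elements $u_1,\dots,u_d$ that form a transcendence basis of every residue field of $Q(Z)$. A \textit{subvariety} is an integral closed subspace, and $[x]$ is the class of $x$.

\begin{theorem}\label{finite}
For a finite equivalence relation $R$ on a space $X$ in characteristic zero, the following are equivalent:
\begin{enumerate}
\item[(i)] $X/R$ exists.
\item[(ii)] The lengths of the fibers of $Z\to Z/R$ are bounded as $Z$ runs over the finite subschemes of $X$.
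\item[(iii)] Every subvariety $W\subset X$ has a Zariski dense set of points $x$ such that $\n_{[x]}$ generates an ideal of finite colength in $\widehat\OO_{W,x}$.
\item[(iv)] Every closed subspace of $X$ has enough rational invariants.
\end{enumerate}
\end{theorem}

Condition (iii) is automatic when $W$ is a point. So a quotient that exists away from finitely many classes exists everywhere.

\subsection{The inductive step}
The main work is in the next proposition. The reduction to a nonreduced subspace of smaller dimension, and the use of symmetric functions, follow the inductive plan of \cite{Kol}. Theorem \ref{formal} allows us to carry it out in complete local rings.

\begin{proposition}\label{step}
Let $\dim X=d>0$. Suppose that $X$ has enough rational invariants, and that $Z/R$ exists for every closed subspace $Z$ of dimension less than $d$. Then $X/R$ exists.
\end{proposition}

We fix a class $F$ and verify condition (iii) of Theorem \ref{formal}. There are two stages:
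\begin{itemize}
\item We find an invariant system of parameters in a finite birational extension of the henselian ring of $X$ along $F$.
\item Over the power series ring in these parameters, $p_1^*-p_2^*$ is linear. The Artin--Rees lemma then lets us correct the invariants of a sufficiently thick $Z$ to invariants of $X$.
\end{itemize}

Put $B=\prod_{x\in F}\OO^h_{X,x}$ and $C=\prod_{z\in F\times F}\OO^h_{R,z}$, and let $\m$ be the Jacobson radical of $B$. The projections induce finite maps $s,t:B\to C$. We write $D=s-t$, here and for the other pairs of rings below. The \textit{dimension} of a prime $\fp$ in a finite $B$-algebra is the dimension of the quotient by $\fp$; it equals the transcendence degree of the residue field of $\fp$ over $k$.

If $\dim B<d$, then $X$ agrees near $F$ with a closed subspace of smaller dimension, and there is nothing to prove. Otherwise, let $Q$ and $Q'$ be the products of the localizations of $B$ and of $C$ at their primes of dimension $d$. They are Artinian, and $Q'=C\otimes_BQ$ through either $s$ or $t$. The rational invariants of $X$ generate a field $K=k(u_1,\dots,u_d)\subset Q$ on which $s=t$. All residue fields of $Q$ and $Q'$ are algebraic over $K$.

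\begin{lemma}\label{hensel}
Every element in the equalizer of $Q_{\red}\rightrightarrows Q'_{\red}$ lifts to the equalizer of $Q\rightrightarrows Q'$. The same holds for $Q(Z)\rightrightarrows Q(R_Z)$ whenever $Z$ has enough rational invariants.
\end{lemma}

\begin{proof}
The element is a root of a separable polynomial over $K$, so it lifts to a root $a\in Q$ by Hensel's lemma. Then $s(a)$ and $t(a)$ are roots of the same separable polynomial and agree modulo nilpotents, so they are equal. The second case is identical.
\end{proof}

\begin{lemma}\label{parameters}
There are finitely many invariant elements of $Q$ which generate a finite $B$-algebra $B_1\subset Q$, and which generate an ideal of $B_1$ with the same radical as $\m B_1$.
\end{lemma}

\begin{proof}
Let $E$ be the set of $K$-algebra maps $Q\to\overline K$. Write $\xi\sim\eta$ if $(\xi,\eta)=(\zeta s,\zeta t)$ for some $K$-algebra map $\zeta:Q'\to\overline K$. Reflexivity, symmetry and transitivity of $R$ give morphisms from $X_{\red}$, $R_{\red}$ and $(R\times_XR)_{\red}$ to $R$. On henselizations they give maps from $C$ to $B_{\red}$, $C_{\red}$ and $(C\otimes_{t,B,s}C)_{\red}$, which show that $\sim$ is an equivalence relation. It is preserved by $\operatorname{Gal}(\overline K/K)$. Since $s$ is finite, its classes have at most $m$ elements for some $m$.

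Take $b\in\m$. For $1\leq j\leq m$, let $e_j(\xi)$ be the $j$-th elementary symmetric function of the family $(\eta(b))_{\eta\sim\xi}$. The function $e_j:E\to\overline K$ is Galois equivariant, so it is given by an element $e_j\in Q_{\red}$. It is constant on classes, so by Lemma \ref{hensel} it has an invariant lift $\tilde e_j\in Q$. By construction,
\begin{equation}\label{charpoly}
b^m-\tilde e_1b^{m-1}+\dots+(-1)^m\tilde e_m\quad\text{is nilpotent in }Q.
\end{equation}

Call an element \textit{integral over} an ideal if it is a root of a monic polynomial whose other coefficients lie in that ideal. Since $t(b)$ lies in the radical of $s(\m)C$, it is integral over $s(\m)$ (\cite{AM}, Lemma 5.14). Thus $\eta(b)$ is integral over $\xi(\m)$ whenever $\eta\sim\xi$. By the same lemma, so is $e_j(\xi)$. Choose one $\xi$ for each residue field of $Q$, lift the resulting equations to $B$, multiply them, and raise the product to a high power. This shows that $\tilde e_j$ is integral over $\m$.

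Now take all the $\tilde e_j$, as $b$ runs over a finite set of generators of $\m$. They generate a finite $B$-algebra $B_1$ and lie in the radical of $\m B_1$. By \eqref{charpoly}, the radical of the ideal they generate contains $\m B_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $C_1\subset Q'$ be the $C$-algebra generated by the images of the invariants of Lemma \ref{parameters}. Then $s$ and $t$ induce finite maps $B_1\to C_1$. The natural maps
\[\beta:B\to B_1,\qquad\gamma:C\to C_1\]
are finite, satisfy $D\beta=\gamma D$, and are isomorphisms at all primes of dimension $d$. Since $\dim B_1=d$, we can choose $k$-linear combinations $a_1,\dots,a_d$ of these invariants that still generate an ideal with the same radical as $\m B_1$. Let a hat denote completion at the Jacobson radical. Through $T_i\mapsto a_i$, the rings $\widehat B_1$ and $\widehat C_1$ are finite over $P=k[[T_1,\dots,T_d]]$, and $D:\widehat B_1\to\widehat C_1$ is $P$-linear.

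Call an ideal \textit{large} if the quotient by it has dimension less than $d$. Products of large ideals are large, and so are their preimages under finite maps. The annihilators of $\ker\beta$ and $\ker\gamma$ are large, and by Artin--Rees their high powers meet these kernels trivially. Hence there are large ideals $\fc\subset C$ and $\fb\subset\m$ with
\[\fc\cap\ker\gamma=0,\qquad\fb\cap\ker\beta=0,\qquad s(\fb),\,t(\fb)\subset\fc.\]

The annihilator of the $B$-module $B_1/\beta(\fb)$ is large. It generates a large ideal of $B_1$ contained in $\beta(\fb)$. The $a_i$ are algebraically dependent modulo each minimal prime of this ideal, so the ideal contains $h=H(a_1,\dots,a_d)$ for some nonzero polynomial $H$. Thus $hB_1\subset\beta(\fb)$. Moreover $hB_1$ is large, because $\widehat B_1/(h)$ is finite over $P/(H)$. For $n\geq1$, the ideal
\[\fb_n=\fb\cap\beta^{-1}(h^nB_1)\subset B\]
is therefore large, and $\beta$ maps it bijectively onto $h^nB_1$.

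Let $h_0\in\fb_1$ be the element with $\beta(h_0)=h$. Then $Dh_0\in\fc\cap\ker\gamma=0$, so $h_0$ is invariant. If $b\in\fb_1$ and $\beta(b)=hv$, choose $b'\in\fb_1$ with $\beta(b')=hv^2$. Then $b^2-h_0b'\in\fb\cap\ker\beta=0$. Consequently
\begin{equation}\label{radical}
\fb_1\subset\sqrt{h_0B}.
\end{equation}

By the Artin--Rees lemma over $P$, there is an $n\geq 1$ with
\begin{equation}\label{AR}
D(\widehat B_1)\cap h^n\widehat C_1\subset D(h\widehat B_1).
\end{equation}
Let $Z\subset X$ be the scheme theoretic image of $\Spec B/\fb_n$. It contains $F$ and has dimension less than $d$, so $Z/R$ exists. Apply Theorem \ref{formal} to $Z$, and lift the resulting formal invariants to $\widehat B$. We get $f_1,\dots,f_r\in\m\widehat B$ such that $(f_1,\dots,f_r)+\fb_n\widehat B$ has finite colength and
\[Df_i\in s(\fb_n)\widehat C+t(\fb_n)\widehat C.\]
In particular, $Df_i\in\fc\widehat C$ and $D\beta(f_i)\in h^n\widehat C_1$. By \eqref{AR}, there are $g_i\in\fb_1\widehat B$ with $D\beta(f_i-g_i)=0$. Then $D(f_i-g_i)$ lies both in $\fc\widehat C$ and in the kernel of $\widehat C\to\widehat C_1$. These ideals meet trivially, since completion is exact.

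So $h_0$ and the $f_i-g_i$ belong to $\n_F$. By \eqref{radical}, the radical of the ideal they generate contains $\fb_1$, hence the $g_i$, hence the $f_i$. This ideal therefore has finite colength. As $F$ was arbitrary, Theorem \ref{formal} shows that $X/R$ exists.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

(i)$\Rightarrow$(ii). The quotient of a finite scheme $Z$ exists by Lemma \ref{basic}(b), and $Z\to X/R$ factors through it. So every fiber of $Z\to Z/R$ is a subscheme of a fiber of the finite morphism $X\to X/R$.

(ii)$\Rightarrow$(iii). Let $\ell$ be the bound and let $F$ be a class. Write $\widehat B=\widehat\OO_{X,F}$, with Jacobson radical $\m$. Let $\n_n$ be the space of invariant functions on $\Spec\widehat B/\m^n$ that vanish on $F$, so that $\n_F=\varprojlim\n_n$. The $\n_n$ are finite dimensional. Hence, for $m\gg n$, the spaces $\n_m$ and $\n_F$ have the same image in $\n_n$. It follows that $\widehat B/(\m^n+\n_F\widehat B)$ is a quotient of $(\widehat B/\m^m)/(\n_m)$, whose length is at most $\ell$. This holds for all $n$, so $\n_F\widehat B$ has finite colength. In particular, the condition in (iii) holds at every point.

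(iii)$\Rightarrow$(iv). Let $Z\subset X$ be closed of dimension $d$. Choose an $R_Z$-saturated closed subset $E\subset Z$ of dimension less than $d$, outside which $Z_{\red}$ is smooth and both $Z$ and $R_Z$ have pure dimension $d$. On a $d$-dimensional component $W$ of $Z$, pick a point $x\notin E$ as in (iii).

Let $y\in Z$ be equivalent to $x$. The spectra of $\widehat\OO_{Z,x}$ and $\widehat\OO_{Z,y}$ are irreducible of dimension $d$. The spectrum of $\widehat\OO_{R_Z,(x,y)}$ has dimension $d$ and is finite over both, so it surjects onto both. The zero sets of $\n_{[x]}$ in the first two spectra have the same preimage in the third. The first zero set is the closed point, and therefore so is the second.

By Theorem \ref{formal}, the class of $x$ in $Z$ has a saturated neighborhood with a quotient. Letting $W$ vary, we get an open $G\subset Z$ that meets every $d$-dimensional component and has a quotient $G\to V$. Choose $d$ elements of $Q(V)$ that form a transcendence basis of each residue field. Their pullbacks are the required invariants.

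(iv)$\Rightarrow$(i). Condition (iv) passes to closed subspaces. Use induction on $\dim X$, with Lemma \ref{basic}(b) in dimension zero and Proposition \ref{step} for the inductive step. \qed

\subsection{The obstruction}
We now make the failure of (iv) explicit. Let $Z\subset X$ be closed of dimension $d$, and let $J$ and $J'$ be the nilradicals of $Q(Z)$ and $Q(R_Z)$. Suppose that $u_1,\dots,u_d\in Q(Z)$ form a transcendence basis of each residue field, and that $Du_i\in J'^n$ for some $n\geq1$. Put $K=k(u_1,\dots,u_d)\subset Q(Z)$, and let $K$ act on $Q(R_Z)$ through $s$. We have $D(K)\subset J'^n$ and
\[D(ab)=s(a)D(b)+D(a)t(b).\]
It follows that $D:J\to Q(R_Z)/J'^{n+1}$ is a linear map of finite dimensional $K$-vector spaces. If $M$ is its cokernel, then $D$ induces a derivation
\[\delta(Z,u,n):K\to M.\]
This derivation vanishes exactly when the $u_i$ can be changed by nilpotents so that $Du_i\in J'^{n+1}$.

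\begin{corollary}\label{algorithm}
The quotient $X/R$ exists if and only if all the derivations $\delta(Z,u,n)$ vanish. For affine $X$ over $\overline{\mathbb Q}$, there is an algorithm that decides whether $X/R$ exists.
\end{corollary}

\begin{proof}
If $Z$ has enough rational invariants, then every $\delta(Z,u,n)$ vanishes by Lemma \ref{hensel}. Conversely, a choice of $u$ with $n=1$ always exists. Indeed, outside a saturated subset of dimension less than $d$, the space $Z_{\red}$ is smooth and $(R_Z)_{\red}$ is a finite \'etale equivalence relation on it, which has a quotient. If all the derivations vanish, we can increase $n$ until $J'^n=0$, and so $Z$ has enough rational invariants. The first assertion now follows from Theorem \ref{finite}.

Let $X$ be affine. If $X/R$ exists, it is affine by Chevalley's theorem (\cite{Knu}, III.4.1). Together with Lemma \ref{basic}(b), this shows that $X/R$ exists if and only if there is a finite invariant morphism $X\to\A^r$. Run two searches in parallel: one for such a morphism, and one for a triple $(Z,u,n)$ with $\delta(Z,u,n)\neq0$. In both, the candidates can be enumerated, and each can be tested by Gr\"obner bases and linear algebra over a function field. Exactly one of the searches terminates.
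\end{proof}

\section{Quotients in the K\"ahler case}\label{seckahler}

In this section $k=\C$, the spaces $X$ and $R$ are reduced, and $R$ is finite. A \textit{closed $(1,1)$-form} $\omega$ on an open set $N\subset X^{\an}$ is given by local potentials, $\omega=i\partial\bar\partial\varphi$. Each $\varphi$ is the restriction of a real $C^\infty$ function under a local embedding in some $\C^n$, and two potentials differ locally by the real part of a holomorphic function. On a manifold this is the usual notion of a smooth closed real $(1,1)$-form. In general, $\omega$ can be pulled back to any complex manifold that maps to $N$.

We call $\omega$ \textit{invariant} if $p_1^*\omega=p_2^*\omega$ on the smooth locus of $R^{\an}\cap(N\times N)$. We call it \textit{generically nondegenerate} if, for every subvariety $W\subset X$ that meets $N$, its restriction to $W$ is nondegenerate at some smooth point of $W\cap N$. A K\"ahler form, for which the potentials are strictly plurisubharmonic in $\C^n$, has this property.

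\begin{theorem}\label{kahler}
The quotient $X/R$ exists if and only if every class has a saturated open neighborhood in $X^{\an}$ that carries an invariant, generically nondegenerate, closed $(1,1)$-form. In particular, $X/R$ exists if $X$ has an invariant K\"ahler form.
\end{theorem}

We will produce formal holomorphic functions from a potential by treating its holomorphic and antiholomorphic variables as independent. This device comes from Bochner's canonical coordinates and Calabi's diastasis (\cite{Boc}, \cite{Cal}).

\begin{lemma}\label{inject}
Let $\widetilde R\to R^\nu\to R$ be a resolution of singularities of the normalization of $R$, and let $z$ be a point of $R$. For each $\rho\in R^\nu$ over $z$, choose any $\tilde\rho\in\widetilde R$ over $\rho$. Then $\widehat\OO_{R,z}\to\prod_\rho\widehat\OO_{\widetilde R,\tilde\rho}$ is injective.
\end{lemma}

\begin{proof}
The map $\widehat\OO_{R,z}\to\prod_\rho\widehat\OO_{R^\nu,\rho}$ is injective by exactness of completion. Each $\widehat\OO_{R^\nu,\rho}$ is a domain. It is finite over $\C[[u_1,\dots,u_e]]$, where $u$ is an algebraic system of parameters at $\rho$, and each of its nonzero ideals meets this subring nontrivially. So it suffices to show that $\C[[u]]$ injects into $\widehat\OO_{\widetilde R,\tilde\rho}$.

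The map $u$ is generically finite on $\widetilde R$ near $\tilde\rho$, so its Jacobian determinant is a nonzero element of this domain. If $G\neq0$ were a power series of least order with $G(u)=0$, the chain rule would give $(\partial G/\partial u_j)(u)=0$ for all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kahler}]
Suppose that $q:X\to Y$ is a geometric quotient. Embed $Y^{\an}$ locally in $\C^n$ and pull back the standard K\"ahler form. The result is invariant. It is generically nondegenerate because $q$ is finite, hence generically an immersion on each subvariety.

For the converse, we verify condition (iii) of Theorem \ref{finite} for a subvariety $W$ of dimension $d>0$. Fix a saturated open set $N$ that meets $W$ and carries a form $\omega$ as in the statement.

\smallskip\noindent\textit{Choice of the class.} Let $Z=p_2(p_1^{-1}W)$ be the saturation of $W$; it has dimension $d$. Let $Z_1\subset R$ be its preimage under either projection, and let $Z_2\subset R^\nu$ be the preimage of $Z_1$. Over each $d$-dimensional component of $Z_2$, choose a $d$-dimensional subvariety of $\widetilde R$ that maps onto it, and let $Z_3$ be the union of these. Give all four sets their reduced structure. By generic smoothness, there is a saturated closed $E\subset Z$ of dimension less than $d$, away from which $Z$ is smooth of pure dimension $d$ and the maps
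\[Z_3\to Z_2\to Z_1\rightrightarrows Z\]
are \'etale and surjective. The points of $(W\cap N)\setminus E$ at which $\omega|_W$ is nondegenerate form a nonempty classically open subset of $W$, which is Zariski dense. Let $x$ be one of them, and let $F=[x]$.

For $y\in F$, the germ of $Z_1$ at $(x,y)$ is the graph of a holomorphic isomorphism $\iota_y:(W,x)\to(Z,y)$, and $\iota_x$ is the identity. By transitivity, $(\iota_y,\iota_z)$ maps $(W,x)$ into the germ of $Z_1$ at $(y,z)$. So for every $\rho\in R^\nu$ over $(y,z)\in F\times F$, there are a point $\tilde\rho\in Z_3$ over $\rho$ and a holomorphic germ
\[\sigma:(W,x)\to(\widetilde R,\tilde\rho)\quad\text{lifting}\quad(\iota_y,\iota_z).\]

\smallskip\noindent\textit{Construction of the functions.} Choose coordinates $w_1,\dots,w_d$ on $(W,x)$. For each $y\in F$, embed $(X,y)$ in $(\C^n,0)$ with coordinates $\zeta$, choose a potential $\varphi_y$, and write its Taylor series as $\Phi_y(\zeta,\bar\zeta)$. A bar over a power series will denote conjugation of its coefficients. With new variables $w'_1,\dots,w'_d$, put
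\[\Psi_y(\zeta,w')=\Phi_y\bigl(\zeta,\bar\iota_y(w')\bigr),\qquad
f_{j,y}(\zeta)=\frac{\partial\Psi_y}{\partial w'_j}(\zeta,0)-\frac{\partial\Psi_y}{\partial w'_j}(0,0).\]
For $j=1,\dots,d$, the family $f_j=(f_{j,y})_{y\in F}$ defines an element of $\widehat\OO_{X,F}$ that vanishes on $F$. The Jacobian matrix at $x$ of the restrictions of the $f_j$ to $W$ is $\bigl(\partial^2(\varphi_x|_W)/\partial w_i\partial\bar w_j\bigr)$, which is invertible. So the $f_j$ generate the maximal ideal of $\widehat\OO_{W,x}$. It remains to show that they are invariant.

\smallskip\noindent\textit{Invariance.} Take $y,z,\rho,\tilde\rho,\sigma$ as above. Choose coordinates $v$ on $(\widetilde R,\tilde\rho)$, and let $\alpha$ and $\beta$ be the projections of this germ to $(X,y)$ and $(X,z)$. We have $\alpha^*\omega=\beta^*\omega$ on a dense open set, and hence everywhere. Thus $\varphi_y\circ\alpha-\varphi_z\circ\beta$ is pluriharmonic, and equals $2\operatorname{Re}G$ for a holomorphic germ $G$. Comparing Taylor series gives an identity in independent variables $v,v'$:
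\[\Phi_y\bigl(\alpha(v),\bar\alpha(v')\bigr)-\Phi_z\bigl(\beta(v),\bar\beta(v')\bigr)=G(v)+\bar G(v').\]
Substitute $v'=\bar\sigma(w')$. Since $\alpha\sigma=\iota_y$ and $\beta\sigma=\iota_z$, we get
\[\Psi_y(\alpha(v),w')-\Psi_z(\beta(v),w')=G(v)+\bar G(\bar\sigma(w')).\]
Differentiating with respect to $w'_j$ at $w'=0$ shows that $f_{j,y}\circ\alpha-f_{j,z}\circ\beta$ is constant. It vanishes at $v=0$, so it is zero. This holds for every $\rho$ over $(y,z)$, and Lemma \ref{inject} gives $p_1^*f_j=p_2^*f_j$ in $\widehat\OO_{R,(y,z)}$. Therefore $f_j\in\n_F$, as required.
\end{proof}

The proof uses the whole Taylor series of the potentials, and this cannot be avoided.

\begin{example}\label{sharp}
Fix $a\geq2$ and put $c=a^2-a-1$, which is not in the semigroup generated by $a$ and $a+1$. On $X=\A^3\amalg\A^3$, let $R$ be the set theoretic relation that identifies the point $(u,v^a,v^{a+1})$ of the first copy with the point $(u+v^c,v^a,v^{a+1})$ of the second. Both parametrizations are finite and injective, so $R$ is a finite equivalence relation. For $a=2$ this is an example from \cite{Kol}, going back to \cite{Hol}.

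A formal invariant $(f_1,f_2)$ along the class of the two origins satisfies
\[f_1(u,v^a,v^{a+1})=f_2(u+v^c,v^a,v^{a+1}).\]
Comparing the coefficients of $v^c$ shows that $f_2(u,0,0)$ is constant. So $X/R$ does not exist.

On the other hand, there is a function $g:\C^2\to\C$, smooth away from the origin, with
\[g(v^a,v^{a+1})=v^c,\qquad g(\lambda^ay,\lambda^{a+1}z)=\lambda^cg(y,z)\quad\text{for }\lambda>0.\]
To construct it, extend $v^c$ from the link of the curve to the unit sphere, and then extend by homogeneity. Since $c>(a-2)(a+1)$, the function $g$ is of class $C^{a-2}$, and its derivatives of order at most $a-2$ vanish at the origin. The potentials
\[|x+g(y,z)|^2+|y|^2+|z|^2\qquad\text{and}\qquad|x|^2+|y|^2+|z|^2\]
on the two copies define an invariant function of class $C^{a-2}$. For $a\geq4$, it is strictly plurisubharmonic near the two $x$-axes. Away from these axes, $R$ glues two smooth closed surfaces by an isomorphism, so the quotient exists there and provides smooth invariant forms. Since $a$ is arbitrary, the criterion of Theorem \ref{kahler} fails for potentials of any finite class $C^m$.
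\end{example}

\end{document}
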